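\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}

\begin{document}
\title{Logarithmic Lower Bounds for Substring Suffix Selection and Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We consider \emph{substring suffix selection}, where a text of length $n$ is
preprocessed so that the $k$-th smallest suffix of any of its substrings can be
reported. We prove that, already for binary texts, a data structure of $S\ge n$
bits needs $\Omega(\log n/\log(2S/n))$ cell probes per query. Thus an index whose
size is proportional to that of the text needs $\Omega(\log n)$ time.

The same argument gives a new lower bound for orthogonal range counting. We show
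that three-dimensional dominance counting in $\Oh(n)$ words needs $\Omega(\log n)$
probes, even if only the parity of the count is wanted. In the plane
$\Oh(\log n/\log\log n)$ probes suffice, so counting in linear space is strictly
harder in three dimensions than in two. We also obtain $\Omega(\log n)$ for
weighted points in the plane.

All the bounds are unconditional and hold for randomized data structures with
bounded error. The best previous bound for these problems was
$\Omega(\log n/\log\log n)$, and no bound above $\Omega(\log n)$ is known for any
explicit static problem with polynomially many queries and linear space.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Finding the suffix of a given rank is the defining operation of a suffix array, and
it can be supported in very little space. For a binary text of length $n$, an index
of $\Oh(n)$ bits returns the $k$-th smallest suffix in $\Oh(\log^{\varepsilon} n)$
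time~\cite{GV05} and the rank of a given suffix in constant time~\cite{KK26b}. Kempa
and Kociumaka~\cite{KK26a} recently showed that the first of these queries needs
$\Omega(\log\log n/\log\log\log n)$ deterministic time in such space.

Babenko, Gawrychowski, Kociumaka and Starikovskaya~\cite{BGKS13} asked the same
question about an arbitrary substring of the text. They answered it in
$\Oh(\log^{2+\varepsilon} n)$ time with $\Oh(n)$ words, and asked how much faster it
can be done. The maximal and the minimal suffix can be found in constant
time~\cite{BGKS13,Koc16}. For a general rank, wavelet suffix trees~\cite{BGKS15} take
$\Oh(\log n)$ time and $\Oh(n)$ words, and the same work gives a lower bound of
$\Omega(\log n/\log\log n)$.

These bounds come from orthogonal range counting, whose complexity in the plane is
known. JaJa, Mortensen and Shi~\cite{JMS04} answer a query in
$\Oh(\log n/\log\log n)$ time with $\Oh(n)$ words, and P\u{a}tra\c{s}cu~\cite{Pat07,Pat11}
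proved this optimal. The cost is expected to grow with the dimension, and it provably
does in the semigroup model~\cite{Cha90}. For unrestricted data structures, however,
the best bound we know of in any fixed dimension is the planar one, even with weights
and even in linear space. The known arguments~\cite{Pat11,WY14} give
$\Omega(\log n/\log(sw/n))$ for $s$ cells of $w$ bits, so they lose a factor
$\log w$ however small $s$ is. This loss has been avoided for problems of a different
kind. Larsen~\cite{Lar12b} proved an $\Omega(\log n)$ bound for polynomial
evaluation in linear space, and Wang and Yin~\cite{WY14} proved a certificate bound of
the same form for high-dimensional near neighbours. No higher bound is known for an
explicit problem with polynomially many queries; see~\cite{DGW19} for the obstacles.

We bring range counting and suffix selection up to this level. We begin with the
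simplest case, weighted points in the plane, and show that $s\ge n$ cells force
$\Omega(\log n/\log(2s/n))$ probes (Theorem~\ref{thm:weighted}). This is Chazelle's
planar semigroup bound~\cite{Cha90}, now without any restriction on the data structure.
We then prove the same bound for \emph{unweighted} points in three dimensions, and for
the parity of the count (Theorem~\ref{thm:3d}). To our knowledge, this is the first
cell-probe separation between two dimensions of range counting in linear space.
Finally, we show that substring suffix selection and rank queries on a binary text
stored in $S\ge n$ bits need $\Omega(\log n/\log(2S/n))$ probes (Theorem~\ref{thm:text}).
The bound also applies to the counting query at the heart of~\cite{BGKS13}, which
takes $\Oh(\log n/\log\log n)$ time in $\Oh(n)$ words. For that query, going down to
$\Oh(n)$ bits provably costs time.

Our proofs use cell sampling~\cite{PTW10,Lar12a,Lar12b}. The sample consists of the
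cells probed by many parallel queries, as in the work of P\u{a}tra\c{s}cu and
Thorup~\cite{PT09}, and its addresses are described as one set, as proposed by Wang
and Yin~\cite{WY14}. For weighted points we apply this to P\u{a}tra\c{s}cu's butterfly
instance~\cite{Pat11}, and little else is needed. The main work is in the unweighted
case, where the sample reaches only a vanishing fraction of the relevant boxes. We show
that these boxes contain clusters with very short descriptions, and that clusters of
different shapes cannot keep capturing the same input points.

The gain over the earlier bounds is a factor $\log\log n$, and it is confined to space
within a factor $\log^{o(1)} n$ of the minimum. We do not give matching upper bounds in
this range, and we make no attempt to optimize constants.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are binary, and $[k]=\{0,\ldots,k-1\}$. We identify $y\in[2^\ell]$ with a
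string of $\ell$ bits, most significant first, and write $y_{\le b}$ for its prefix of
length $b$. The dyadic subintervals of $[2^d]$ are the \emph{nodes} of a complete binary
tree. A node of \emph{height} $j$ has length $2^j$, and $J_j(x)$ is the node of height
$j$ containing $x$. We use standard properties of entropy $H$ and mutual information
$I$, see~\cite{CT06}.

For a text $T$, we write $T[i..j]$ for a substring and $T[r..]$ for a suffix. We compare
strings lexicographically and count only non-empty suffixes. There are three queries.
\begin{itemize}
\item \emph{Selection}: given $i,j,k$, find the starting position of the $k$-th smallest
suffix of $T[i..j]$.
\item \emph{Rank}: given $i,j,r$, count the suffixes of $T[i..j]$ not larger than $T[r..]$.
\item \emph{Window rank}: given $i,j,r$, count the positions $p$ with $i\le p\le j$ such
that $T[p..]$ is not larger than $T[r..]$.
\end{itemize}
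A \emph{dominance counting} query asks for the number of input points that do not exceed
a given point in any coordinate. In the weighted version it asks for their total weight.

We work in the cell-probe model~\cite{Yao81}. A data structure has $s$ cells of $w$ bits,
so it occupies $S=sw$ bits. For inputs of size $n$ we assume $\log n\le w=\Oh(\log n)$. A
query reads at most $t\ge1$ cells, adaptively, and computation is free. Preprocessing and
queries may share random bits, and each answer must be correct with probability at
least $2/3$.

Taking the majority answer of $\Oh(1)$ independent copies makes the error probability an
arbitrarily small constant, and changes $s$ and $t$ by constant factors. Hence reductions
may ask a constant number of queries. Given a distribution of inputs and queries, we may
also fix the random bits. From now on, the data structure is \emph{deterministic and errs
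with probability at most $\delta=10^{-7}$} under the distribution considered. Throughout,
$n$ is sufficiently large.

\section{Cell Samples and Related Tools}
\label{sec:tools}

Let $X$ be a random input. A random query is a pair $(r,x)$ consisting of a \emph{row} $r$
and a \emph{column} $x$, where $x$ is uniform in $[2^{d(r)}]$ given $r$. Choose a budget
$B$ with $tw\le B\le S$, and put
\[
K=\floor{\frac{B}{tw}},\qquad D=t\log\frac{6S}{B}.
\]
Draw queries $q_1,\ldots,q_K$ independently of each other and of $X$, and let $P$ be the
set of addresses they probe. The \emph{sample} $M$ consists of $P$ and the contents of
these cells. A query is \emph{resolved} if it probes only cells in $P$. The sample
determines which queries are resolved and what the data structure answers to them.

All triples $(X,M,q_k)$ have the same distribution, and we write $q=(r,x)$ for $q_1$. This
query has two useful properties. Together with $X$, it is just an independent random
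query. Given $M$, it ranges over many queries, all of them resolved.

\begin{lemma}\label{lem:sample}
If $D\le w$, then \textup{(a)} $I(X;M)\le 2B$, \textup{(b)} $I(q;M)\le D$, and
\textup{(c)} $X$ and $q$ are independent given $M$.
\end{lemma}
\begin{proof}
The set $P$ has at most $Kt\le s$ elements, and $Ktw\ge B/2$. Hence
$H(P)\le Kt\log(\mathrm{e}s/(Kt))\le KD$, and $I(X;M)\le H(M)\le KD+Ktw\le 2B$.

Given $X$, the queries are independent and $M$ is a function of $P$. Therefore
\[
\sum_{k=1}^K I(q_k;M\mid X)\le I(q_1,\ldots,q_K;M\mid X)\le H(P)\le KD .
\]
By symmetry, $I(q;M)\le I(q;M,X)=I(q;M\mid X)\le D$.

The event $M=\mu$ is the intersection of two events. One says that the memory built for
$X$ agrees with $\mu$. The other says that the $K$ queries, when run against $\mu$, probe
exactly the addresses in $\mu$. The first concerns only $X$ and the second only the
queries, which proves (c). \qed
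\end{proof}

For the rest of the section we assume $D\le w$. Let $\nu_r$ be the distribution of the
column of $q$ given $M$ and the row $r$. By Lemma~\ref{lem:sample}(c), it does not change
if we also condition on $X$ or on a function of $X$. A node of positive mass is
\emph{balanced} if each of its halves has at most a fraction $2^{-0.9}$ of its
$\nu_r$-mass. For a query $(r,x)$ with $\nu_r(x)>0$, let $U$ be the set of heights
$j\ge1$ at which $J_j(x)$ is not balanced.

\begin{lemma}\label{lem:balanced}
For the query $q$ we have $\E|U|\le 300D$.
\end{lemma}
\begin{proof}
Reveal the bits of $x$ starting from the most significant one. By the chain rule,
$I(x;M\mid r)$ is the expected sum, over the nodes $J_j(x)$ with $j\ge1$, of $1-H_2(p)$.
Here $H_2$ is the binary entropy and $p$ is the fraction of the node's mass in its left
half. By Pinsker's inequality, an unbalanced node contributes at least
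$\frac{2}{\ln 2}(2^{-0.9}-\frac12)^2>\frac1{300}$. Finally, $I(x;M\mid r)\le I(q;M)\le D$. \qed
\end{proof}

We will reveal the input in stages. Let $Y$ be a function of $X$, describing the part
revealed so far. A resolved query is \emph{reliable} if, given $M$ and $Y$, its answer is
wrong with probability at most $1/1000$. This property is determined by $M$ and $Y$. A
query $(r,x)$ is \emph{split at height $j$} if it is reliable and there is a reliable query
$(r,x')$ such that $x$ and $x'$ lie in different halves of $J_j(x)$.

\begin{lemma}\label{lem:split}
Let $1\le j\le\min_r d(r)$. The probability that $j\notin U$ and $q$ is not split at height
$j$ is at most $1/2500$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sample}(c), the conditional error probability of $q$ given $M$ and $Y$
has expectation at most $\delta$. So $q$ is unreliable with probability at most
$1000\delta$.

Fix $M$, $Y$ and $r$. Call a node \emph{defective} if it is balanced and one of its halves
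contains no reliable query of the row. That half carries more than a third of the node's
mass, all of it on unreliable queries. Hence, overall, $J_j(x)$ is defective with
probability at most $3000\delta$. If $q$ is reliable and $J_j(x)$ is balanced but not
defective, then $q$ is split. The total is $4000\delta=1/2500$. \qed
\end{proof}

The last tool says that useful queries occur in many different places.

\begin{fact}\label{fct:spread}
Partition the queries into $Z$ classes of equal probability. Consider a property of queries
that may depend on $X$ and $M$, and that $q$ has with probability at least $\gamma$. If
$K\ge\gamma Z/2\ge5$, then the expected number of classes containing a query with this
property is at least $\gamma^2Z/5$.
\end{fact}
\begin{proof}
Let $K_0=\floor{\gamma Z/2}\ge 2\gamma Z/5$. For $k\le K_0$, the query $q_k$ shares its class
with an earlier query with probability at most $K_0/Z\le\gamma/2$. So it has the property
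and lies in a new class with probability at least $\gamma/2$. Sum over $k$. \qed
\end{proof}

\section{Weighted Range Counting}
\label{sec:weighted}

We first apply the tools to weighted points. Let $Z=2^m$. For $b=1,\ldots,m$, a
\emph{rectangle of depth $b$} is a pair $(v,J)$, where $v\in\{0,1\}^b$ and $J$ is a node of
height $b$ in $[2^m]$. There are $Z$ rectangles of each depth. The input $X$ assigns to
each rectangle an independent uniform weight $W(v,J)\in[2^w]$. A query has a uniform row
$y\in[2^m]$ and a uniform column $x\in[2^m]$. It asks for
\[
f(y,x)=\sum_{b\,:\ x\text{ is in the right half of }J_b(x)} W\bigl(y_{\le b},J_b(x)\bigr)
\pmod{2^w}.
\]
Each weight is added on an axis-parallel rectangle of queries. Placing the weights
$\pm W\bmod 2^w$ at its four corners turns $f$ into a dominance sum over at most $4mZ$
points.

\begin{lemma}\label{lem:weighted}
Let $B=mZw/200$ and $S\ge B$. Every data structure for $f$ has $D>10^{-8}m$.
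\end{lemma}
\begin{proof}
Suppose $D\le10^{-8}m$. Then $D\le w$ and $K\ge Z/4$. Fix $b$, and let $Y$ consist of the
weights of depth less than $b$.

Let $(y,x)$ and $(y,x')$ be reliable, with $x$ in the left half and $x'$ in the right half of
a node $J$ of height $b$. In $f(y,x')-f(y,x)$ the terms of depth greater than $b$ cancel, and
those of smaller depth are known from $Y$. Thus $M$ and $Y$ determine $W(y_{\le b},J)$ with
error probability at most $0.002$. By Fano's inequality, its conditional entropy is at most
$1+0.002w\le w/2$.

By Lemmas~\ref{lem:balanced} and~\ref{lem:split}, for at least $m/2$ depths $b$ the query $q$
is split at height $b$ with probability at least $1/2$. For such $b$, classify queries by
their rectangle $(y_{\le b},J_b(x))$. By Fact~\ref{fct:spread}, the previous paragraph applies
to at least $Z/20$ weights of depth $b$ in expectation. The chain rule over the depths gives
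\[
I(X;M)\ge \frac m2\cdot\frac Z{20}\cdot\frac w2>2B,
\]
contradicting Lemma~\ref{lem:sample}(a). \qed
\end{proof}

Choosing the largest $m$ with $4m2^m\le n$, we obtain the following.

\begin{theorem}\label{thm:weighted}
A data structure of $s\ge n$ cells for dominance counting on $n$ planar points with $w$-bit
weights needs $\Omega(\log n/\log(2s/n))$ probes per query.
\end{theorem}

\section{Strided Counting}
\label{sec:strided}

Both remaining results follow from one problem about arrays. Let $n=2^m$, and set
\[
\ell=\floor{m/4},\quad g=\ceil{4\log m},\quad \Delta=\ceil{m^{0.9}},\quad
C=\{0,g,2g,\ldots,(\Delta-1)g\}.
\]
The elements of $C$ are \emph{strides}. The largest one, $c^*$, is $o(m)$. The input is an
array $A[0..n-1]$ with values in $[2^\ell]$. A \emph{strided counting} query has a row
$(c,u,y)$, where $c\in C$, $u\in[2^c]$ and $y\in[2^\ell]$, and a column $x\in[2^{m-c}]$. It
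asks for the parity of
\[
a(c,u,y,x)=\bigl|\{z\in[x+1] : A[u+z2^c]\le y\}\bigr|.
\]
The input $X=A$ is uniformly random. A random query picks $c$ uniformly, and then $u$, $y$ and
$x$ uniformly and independently.

Comparing two answers now yields a single bit, so we need many more comparisons than there are
sampled queries. With one stride the problem is planar and the sample need not supply enough of
them. With $\Delta$ strides it does, but comparisons in different strides might all concern the
same few entries of $A$. Most of this section is devoted to excluding that possibility.

We fix the absolute constants
\[
\gamma=\frac1{400},\qquad \kappa=\frac{85}{\gamma},\qquad
\lambda=2^{-40(3\kappa+5)/\gamma^2},\qquad \eta=\frac{\gamma^2\lambda}{1300}.
\]
We take $B=\eta n\ell$, and assume that $S\ge B$ and, towards a contradiction, that
\begin{equation}\label{eq:assume}
D\le10^{-8}\ell .
\end{equation}
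Then $D\le w$ and $t\le\ell$, so Section~\ref{sec:tools} applies and $K\ge\floor{\eta n/w}$.

A \emph{depth} is an even integer $b$ with $\ell/2\le b\le\ell-2$. There are at least $\ell/5$
depths, and each satisfies $c^*\le b$ and $c^*+b+g\le m$. At depth $b$, the revealed part $Y$ of
the input is the array $A_{\le b}$ of the length-$b$ prefixes of all values.

\subsection{Exposed Indices}

An index $i$ is \emph{exposed} at depth $b$ if there are two reliable queries with the same row
$(c,u,y)$ and columns $x<x'$ such that
\begin{enumerate}
\item bits $b+1$ and $b+2$ of $y$ differ, and
\item $i$ is the only index of the form $u+z2^c$, $x<z\le x'$, with $A[i]_{\le b}=y_{\le b}$.
\end{enumerate}
The set $E_b$ of exposed indices is determined by $M$ and $A_{\le b}$.

\begin{lemma}\label{lem:exposed}
$I(A;M)\ge\frac13\sum_b\E|E_b|$, where the sum is over all depths.
\end{lemma}
\begin{proof}
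Fix $M$ and $A_{\le b}$, and let $i\in E_b$. For every other index $u+z2^c$ with $x<z\le x'$, the
prefix of its value already decides the comparison with $y$. Hence the two answers tell us whether
$A[i]\le y$, with error probability at most $0.002$.

The two bits of $y$ following $y_{\le b}$ are $01$ or $10$. So the corresponding bits of $A[i]$ are
not $11$ if $A[i]\le y$, and not $00$ otherwise. One of their four values therefore has probability
at most $0.002$, and their entropy is at most $\log3+H_2(0.002)<2-\frac13$.

By subadditivity, bits $b+1$ and $b+2$ of all entries have entropy at most $2n-\frac13\E|E_b|$ given
$M$ and $A_{\le b}$. Apply the chain rule, revealing the bits of all entries in order of
significance. \qed
\end{proof}

\subsection{Boxes and Clusters}

Fix a depth $b$. A \emph{box} is a tuple $(c,u,v,J)$, where $c\in C$, $u\in[2^c]$,
$v\in\{0,1\}^b$, and $J$ is a node of height $b$ in $[2^{m-c}]$. It \emph{contains} the index
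$i=u+z2^c$ if $z\in J$ and $A[i]_{\le b}=v$. There are $n$ boxes for each stride, and a box contains
one index on average.

A \emph{zone} is defined in the same way with $J$ of height $b+g$. It consists of $2^g$ boxes, which
are the leaves of a binary tree of height $g$. The number of zones is $Z=\Delta n/2^g$. The box of a
query $(c,u,y,x)$ is $(c,u,y_{\le b},J_b(x))$, and its zone is $(c,u,y_{\le b},J_{b+g}(x))$. The zone
of a random query is uniformly distributed.

Put $R=\floor{\lambda2^g/\Delta}$. Since $R=\Theta(m^{3.1})$ and $2^{0.8g}=\Theta(m^{3.2})$, we have
\begin{equation}\label{eq:R}
g\le R\le\tfrac{\gamma}{2}\,2^{0.8g},\qquad \lambda n/2\le RZ\le\lambda n .
\end{equation}
A set of boxes in a zone \emph{spans} the subtree formed by these boxes and their ancestors in the
zone's tree. A \emph{cluster} is a set of $R$ boxes of one zone that spans at most $\kappa R$ nodes.
A \emph{family} consists of at most one cluster from each zone. Its \emph{overlap} is
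$\sum_i\max(h_i-1,0)$, where $h_i$ is the number of its boxes that contain the index $i$.

The next lemma does not involve the data structure. It holds for all families at once, so we can
apply it to a family chosen after seeing $A$ and $M$.

\begin{lemma}\label{lem:overlap}
With probability at least $1-2^{-\lambda n}$ over $A$, every family has overlap at most
$\gamma^2\lambda n/40$.
\end{lemma}
\begin{proof}
A cluster of a given zone is described by listing its subtree in preorder, with two bits per node
saying which children are present. These descriptions are prefix-free, so a zone has at most
$2^{2\kappa R}$ clusters. By~\eqref{eq:R}, there are at most $2^{3\kappa RZ}\le2^{3\kappa\lambda n}$
families.

Fix a family, and choose $(i,v)\in[n]\times\{0,1\}^b$ uniformly. For $c\in C$, let $\chi_c$ indicate
that the box of stride $c$ which would contain $i$ if $A[i]_{\le b}=v$ belongs to the family. Put
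$h(i,v)=\sum_c\chi_c$. Here we number the bits of $i$ from $0$, starting at the least significant one.
The box in question depends only on $v$ and on the bits of $i$ outside $[c,c+b)$.

Call the bits in positions $[c+b,c+b+g)$ \emph{fresh for $c$}. Given $v$ and all other bits of $i$, the
zone is fixed and the fresh bits select one of its boxes uniformly. So $\chi_c=1$ with conditional
probability at most $R/2^g\le\lambda/\Delta$. A larger stride $c'$ satisfies $c'\le c+b$ and
$c'+b\ge c+b+g$. Hence the bits fresh for $c$ lie in $[c',c'+b)$ and do not affect $\chi_{c'}$.

Let $\theta=1/\lambda$. Averaging over the fresh bits of the smallest stride, then of the next one, and
so on, gives
\[
\E\,\theta^{h(i,v)}\le(1+\theta\lambda/\Delta)^\Delta\le\mathrm{e},
\qquad\text{so}\qquad
\E\,\theta^{\max(h(i,v)-1,0)}\le1+\mathrm{e}\lambda .
\]
The prefixes $A[i]_{\le b}$ are independent and uniform. By the inequality of arithmetic and geometric
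means,
\[
\E_A\,\theta^{\mathrm{overlap}}=\prod_{i\in[n]}\E_v\,\theta^{\max(h(i,v)-1,0)}
\le(1+\mathrm{e}\lambda)^n\le2^{4\lambda n}.
\]
By the choice of $\lambda$ we have $\theta^{\gamma^2\lambda n/40}=2^{(3\kappa+5)\lambda n}$. By Markov's
inequality, the overlap exceeds $\gamma^2\lambda n/40$ with probability at most
$2^{-(3\kappa+1)\lambda n}$. A union bound over the families completes the proof. \qed
\end{proof}

\subsection{Finding Clusters}

We now show that many zones have a cluster in which every box contains an exposed index. Consider a
query with row $r=(c,u,y)$ and column $x$, where $\nu_r(x)>0$. It is \emph{good} at depth $b$ if the
following conditions hold.
\begin{description}
\item[\textup{(G1)}] Bits $b+1$ and $b+2$ of $y$ differ, and the box of the query contains exactly one
index $u+z2^c$. Moreover, $x$ lies in the first quarter of $J_b(x)$ and $z$ lies in the second.
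\item[\textup{(G2)}] The query is split at height $b$.
\item[\textup{(G3)}] $|U\cap(b,b+h]|\le h/9$ for every $h=1,\ldots,g$.
\end{description}
By (G1) and (G2), the box of a good query contains an exposed index. Indeed, take for $x'$ a reliable
column in the right half of $J_b(x)$. By (G3), at least $8h/9$ of the first $h$ proper ancestors of
$J_b(x)$ are balanced, and so
\begin{equation}\label{eq:decay}
\nu_r(J_b(x))\le2^{-0.8h}\,\nu_r(J_{b+h}(x))\qquad\text{for } h=0,\ldots,g .
\end{equation}
The query is \emph{rich} at depth $b$ if the good queries of its row carry at least a fraction $\gamma$
of the $\nu_r$-mass of $J_{b+g}(x)$.

\begin{lemma}\label{lem:rich}
For at least $\ell/10$ depths, $q$ is rich with probability at least $\gamma$.
\end{lemma}
\begin{proof}
Condition (G1) concerns only $A$ and $q$, which are independent. It holds with probability
\[
\frac12\cdot\frac14\cdot\frac14\bigl(1-2^{-b}\bigr)^{2^b-1}\ge\frac1{32\mathrm{e}}>\frac1{100}.
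\]

Condition (G3) fails for at most $9|U|$ depths, by the usual covering proof of the one-sided maximal
inequality. Take the least failing $b$ not yet covered, choose $h$ witnessing the failure, and cover
$b,\ldots,b+h-1$. The intervals $(b,b+h]$ chosen in this way are disjoint, and each is shorter than nine
times the number of elements of $U$ in it.

Thus at most $10|U|$ depths belong to $U$ or violate (G3). By Lemma~\ref{lem:balanced}
and~\eqref{eq:assume}, the expected number of such depths is at most $3\cdot10^{-5}\ell$. There are at
least $\ell/5$ depths, so for at least $\ell/10$ of them this happens with probability at most
$3\cdot10^{-4}$. For each of these, Lemma~\ref{lem:split} shows that $q$ is good with probability at least
$\frac1{100}-3\cdot10^{-4}-\frac1{2500}\ge2\gamma$.

Given $A$, $M$, $r$ and $J_{b+g}(x)$, the column follows $\nu_r$ restricted to this node. Hence $q$ is good
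but not rich with probability at most $\gamma$. \qed
\end{proof}

\begin{lemma}\label{lem:cluster}
The zone of a rich query has a cluster in which every box contains an exposed index.
\end{lemma}
\begin{proof}
Let $\nu$ be $\nu_r$ conditioned on $J_{b+g}(x)$, viewed as a distribution on the leaves of the zone's tree.
In this proof, heights are measured from these leaves. Let $F$ be the set of leaves containing a good query
of the row $r$. Then $\nu(F)\ge\gamma$, and each leaf of $F$ contains an exposed index and
satisfies~\eqref{eq:decay}.

We prune $F$. As long as some node $V$, of height $h$ say, satisfies
\[
0<\nu(F\cap V)<\tfrac{\gamma}{10}\,2^{-0.4h}\,\nu(V),
\]
we remove from $F$ all leaves below $V$. Each node is used at most once, and the nodes of one height have
total mass $1$. Since $\sum_{h\ge0}2^{-0.4h}<4.2$, we lose mass less than $\gamma/2$.

Now~\eqref{eq:decay} and~\eqref{eq:R} give $|F|\ge\frac\gamma2\,2^{0.8g}\ge R$. Also by~\eqref{eq:decay}, a
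node of height $h$ with some leaf of $F$ below it has at least $\frac\gamma{10}\,2^{0.4h}$ such leaves.
Summing over the heights, $F$ spans at most $42|F|/\gamma$ nodes.

Cut $F$ from left to right into $\floor{|F|/R}\ge|F|/(2R)$ groups of $R$ leaves, discarding the remainder.
The subtree spanned by a group shares at most $g$ nodes with those spanned by earlier groups, because every
shared node is a proper ancestor of the group's first leaf. So some group spans at most
$84R/\gamma+g\le\kappa R$ nodes. \qed
\end{proof}

\begin{theorem}\label{thm:strided}
A data structure of $S\ge n\log n$ bits for strided counting needs
$\Omega\bigl(\log n/\log\frac{2S}{n\log n}\bigr)$ probes per query.
\end{theorem}
\begin{proof}
Assume~\eqref{eq:assume}, and fix one of the depths $b$ given by Lemma~\ref{lem:rich}. We have
$Z=\Theta(n/m^{3.1})$ and $K=\Omega(n/m)$, so Fact~\ref{fct:spread} applies with the zones as classes. The
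expected number of zones with a rich query is at least $\gamma^2Z/5$.

From each of these zones take the cluster of Lemma~\ref{lem:cluster}. By~\eqref{eq:R}, the resulting family has
at most $\lambda n$ boxes, and at least $\gamma^2\lambda n/10$ in expectation. Each box contains an exposed
index, so $|E_b|$ is at least the number of boxes minus the overlap. By Lemma~\ref{lem:overlap},
\[
\E|E_b|\ge\frac{\gamma^2\lambda n}{10}-\frac{\gamma^2\lambda n}{40}-\lambda n\,2^{-\lambda n}
\ge\frac{\gamma^2\lambda n}{20}.
\]
This holds for at least $\ell/10$ depths. Lemma~\ref{lem:exposed} gives
$I(A;M)\ge\gamma^2\lambda n\ell/600>2B$, contradicting Lemma~\ref{lem:sample}(a). Hence
$t\log(6S/B)>10^{-8}\ell$, where $B=\Theta(n\log n)$. \qed
\end{proof}

\subsection{Application to Range Counting}

Let $\rho(i)$ be the number obtained by reversing the $c^*$ least significant bits of $i$ and dropping the
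others. Represent $A$ by the $n$ points $(i,A[i],\rho(i))\in[n]^3$. The condition $i\equiv u\pmod{2^c}$
prescribes the leading $c$ bits of $\rho(i)$, so it confines $\rho(i)$ to an interval. Thus $a(c,u,y,x)$ counts
the points with $i\le u+x2^c$, $A[i]\le y$ and $\rho(i)$ in this interval. It is a difference of two dominance
counts. If $n$ is not a power of two, we round it down and add dummy points that no query dominates.
Theorem~\ref{thm:strided} now yields the following.

\begin{theorem}\label{thm:3d}
A data structure of $s\ge n$ cells for dominance counting on $n$ points in $[n]^3$ needs
$\Omega(\log n/\log(2s/n))$ probes per query, even if it reports only the parity of the count. In particular,
$\Oh(n)$ cells force $\Omega(\log n)$ probes.
\end{theorem}

In two dimensions, $\Oh(n)$ cells and $\Oh(\log n/\log\log n)$ probes suffice~\cite{JMS04}.

\section{Substring Suffix Selection}
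\label{sec:text}

We encode the array $A$ in a text of $\Oh(n\log n)$ bits. Writing points as blocks of a text goes back to Chien
et al.~\cite{CHSTV15}, and Hon et al.~\cite{HSTV12} related position-restricted search in compact space to
three-dimensional range reporting. We need a single text query to answer a strided counting query. To this end,
different offsets within a block will represent different strides.

We first use the alphabet $\#<\$<0<1$. For a stride $c=jg$ and $u\in[2^c]$, let $u_j,\ldots,u_1$ be the digits of
$u$ in base $2^g$, most significant first, each written with $g$ bits. Define the \emph{label}
\[
\Lambda(c,u)=\#\,u_j\,\#\,u_{j-1}\cdots\#\,u_1\,\#\,\$ .
\]
No label is a prefix of another. Write $\Lambda^*(i)=\Lambda(c^*,i\bmod2^{c^*})$. The suffixes of $\Lambda^*(i)$
that begin with $\#$ are exactly the labels $\Lambda(c,i\bmod2^c)$ for $c\in C$.

Let $L=2^{\floor{m/2}}$. The text consists of blocks of two kinds, in which values are written with $\ell$ bits
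and $p$ with $m$ bits.
\begin{itemize}
\item First come, in a fixed order, the \emph{ruler blocks} $\Lambda^*(p)\,y\,1\,p$ for all $p\in[L2^{c^*}]$ and
$y\in[2^\ell]$.
\item They are followed by the \emph{data blocks} $\Lambda^*(i)\,A[i]\,0$ for $i=0,\ldots,n-1$.
\end{itemize}
There are $n^{3/4+o(1)}$ ruler blocks, and every block has $\Theta(m)$ letters. The positions of the blocks do
not depend on $A$. We obtain a binary text $T$ of length $\Theta(n\log n)$ by the order-preserving substitution
\[
\#\mapsto0011,\qquad \$\mapsto0101,\qquad 0\mapsto0111,\qquad 1\mapsto1011 .
\]
Every codeword ends with $1$, and $00$ occurs only at the start of the codeword of $\#$. Hence, in a prefix of $T$
that ends at a block boundary, the suffixes that start at an encoded $\#$ precede all others and keep their
relative order. We may therefore argue over the four-letter alphabet.

\begin{lemma}\label{lem:reduction}
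The value $a(c,u,y,x)$ is determined by one rank query or one window rank query on $T$. It is also determined by
one selection query and one entry of a table of $n^{3/4+o(1)}$ integers that depends on $A$.
\end{lemma}
\begin{proof}
Write $a=a(c,u,y,x)$. Let $T'$ be the prefix of the text ending with the data block of $u+x2^c$. Let $G$ be the set
of suffixes of $T'$ that begin with $\Lambda(c,u)\,y\,1$. They start in the ruler blocks with value $y$ and
$p\equiv u\pmod{2^c}$, so $|G|\ge L$. They are consecutive in lexicographic order and are sorted by $p$. In
particular, their positions and their order do not depend on $A$.

A suffix of $T'$ precedes $G$ exactly if it begins with
\begin{enumerate}
\item a label smaller than $\Lambda(c,u)$, or
\item the label $\Lambda(c,u)$ in a ruler block with value less than $y$, or
\item the label $\Lambda(c,u)$ in a data block with value at most $y$.
\end{enumerate}
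The number $a_0$ of suffixes of the first two kinds depends only on the query. There are $a$ suffixes of the third
kind.

Let $r$ be the position of the smallest element of $G$. The comparison of any other suffix with the one at $r$ is
decided before either leaves its block. Hence both the rank query and the window rank query for $T'$ and $r$ return
$a_0+a+1$.

For selection, tabulate the values $a(c,u,y,x')$ for all $x'$ divisible by $L$. The table has
$\Delta2^\ell n/L=n^{3/4+o(1)}$ entries. Look up $a'=a(c,u,y,L\floor{x/L})$, so that $a-L<a'\le a$, and select the
suffix of $T'$ of rank $k=a_0+a'+L$. Since $a_0+a<k\le a_0+a+L$, this suffix belongs to $G$. Its position tells us
its rank in $G$, which equals $a'+L-a$. This determines $a$. \qed
\end{proof}

Given a length $N$, choose the largest $n=2^m$ for which $|T|\le N$, and pad $T$ with ones at the end. Padding does not
affect Lemma~\ref{lem:reduction}, and $N=\Theta(n\log n)$. An index of $S\ge N$ bits with $t$ probes per query thus
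solves strided counting with $\Oh(S)$ bits and $\Oh(t)$ probes. By Theorem~\ref{thm:strided}, we have proved the
following.

\begin{theorem}\label{thm:text}
A data structure of $S\ge N$ bits that answers selection, rank, or window rank queries on binary texts of length $N$
needs $\Omega(\log N/\log(2S/N))$ probes per query. This holds even if the substring is always a prefix of the text.
In particular, $\Oh(N)$ bits force $\Omega(\log N)$ probes.
\end{theorem}

As observed in~\cite{BGKS13}, a window rank query is a planar counting query on the points $(p,\mathit{ISA}[p])$, where
$\mathit{ISA}$ is the inverse suffix array. By~\cite{JMS04}, it takes $\Oh(\log N/\log\log N)$ time in $\Oh(N\log N)$
bits. So Theorem~\ref{thm:text} is tight for window rank at that size, and it separates $\Oh(N)$ words from $\Oh(N)$ bits.

\section{Conclusion}

We have shown that substring suffix selection and rank need $\Omega(\log n)$ time when the index of a binary text has
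$\Oh(n)$ bits. The same bound holds for dominance counting in $\Oh(n)$ words, both for weighted points in the plane and for
unweighted points in three dimensions. In linear space, unweighted counting is therefore strictly harder in three
dimensions than in two.

We leave two questions. First, what is the exact complexity of these problems in the smallest space? It may well exceed
$\log n$, but proving this would go beyond all known static lower bounds for polynomially many queries. On the upper bound
side, function inversion~\cite{ACDI23} is a natural tool to try. Second, is counting in three dimensions still harder than
in two when $n\log^{\Oh(1)}n$ words are allowed? Our method yields only $\Omega(\log n/\log\log n)$ there.

\begin{thebibliography}{99}
\bibitem{ACDI23} Aronov, B., Cardinal, J., Dallant, J., Iacono, J.: A general technique for searching in implicit sets via
function inversion. arXiv:2311.12471 (2023)
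\bibitem{BGKS13} Babenko, M., Gawrychowski, P., Kociumaka, T., Starikovskaya, T.: Substring suffix selection.
arXiv:1309.5618 (2013)
\bibitem{BGKS15} Babenko, M., Gawrychowski, P., Kociumaka, T., Starikovskaya, T.: Wavelet trees meet suffix trees. In:
SODA (2015)
\bibitem{Cha90} Chazelle, B.: Lower bounds for orthogonal range searching: II. The arithmetic model. J. ACM 37(3) (1990)
\bibitem{CHSTV15} Chien, Y.-F., Hon, W.-K., Shah, R., Thankachan, S.V., Vitter, J.S.: Geometric BWT: compressed text
indexing via sparse suffixes and range searching. Algorithmica 71(2) (2015)
\bibitem{CT06} Cover, T.M., Thomas, J.A.: Elements of Information Theory, 2nd edn. Wiley (2006)
\bibitem{DGW19} Dvir, Z., Golovnev, A., Weinstein, O.: Static data structure lower bounds imply rigidity. In: STOC (2019)
\bibitem{GV05} Grossi, R., Vitter, J.S.: Compressed suffix arrays and suffix trees with applications to text indexing and
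string matching. SIAM J. Comput. 35(2) (2005)
\bibitem{HSTV12} Hon, W.-K., Shah, R., Thankachan, S.V., Vitter, J.S.: On position restricted substring searching in
succinct space. J. Discrete Algorithms 17 (2012)
\bibitem{JMS04} JaJa, J., Mortensen, C.W., Shi, Q.: Space-efficient and fast algorithms for multidimensional dominance
reporting and counting. In: ISAAC (2004)
\bibitem{KK26a} Kempa, D., Kociumaka, T.: Cell-probe lower bounds and complexity-preserving reductions for suffix array
queries. arXiv:2608.19172 (2026)
\bibitem{KK26b} Kempa, D., Kociumaka, T.: Constant-time inverse suffix array queries in compact space and sublinear-time
construction of suffix array indexes. arXiv:2608.19123 (2026)
\bibitem{Koc16} Kociumaka, T.: Minimal suffix and rotation of a substring in optimal time. In: CPM (2016)
\bibitem{Lar12a} Larsen, K.G.: The cell probe complexity of dynamic range counting. In: STOC (2012)
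\bibitem{Lar12b} Larsen, K.G.: Higher cell probe lower bounds for evaluating polynomials. In: FOCS (2012)
\bibitem{PTW10} Panigrahy, R., Talwar, K., Wieder, U.: Lower bounds on near neighbor search via metric expansion. In:
FOCS (2010)
\bibitem{Pat07} P\u{a}tra\c{s}cu, M.: Lower bounds for 2-dimensional range counting. In: STOC (2007)
\bibitem{Pat11} P\u{a}tra\c{s}cu, M.: Unifying the landscape of cell-probe lower bounds. SIAM J. Comput. 40(3) (2011)
\bibitem{PT09} P\u{a}tra\c{s}cu, M., Thorup, M.: Higher lower bounds for near-neighbor and further rich problems. SIAM J.
Comput. 39(2) (2009)
\bibitem{WY14} Wang, Y., Yin, Y.: Certificates in data structures. In: ICALP (2014). arXiv:1404.5743
\bibitem{Yao81} Yao, A.C.: Should tables be sorted? J. ACM 28(3) (1981)
\end{thebibliography}
\end{document}
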